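# Minimal surfaces in flat tori and intersection theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We count nondegenerate closed minimal surfaces of genus $g$ and area at most $A$ in a flat $n$-torus, with the sign $(-1)^{\rm index}$. We prove that the coefficient of $A^{ng}$ in this count is a self-intersection number on the space of Weierstrass data. For $n\ge 2g$ the components dominating $\mathcal M_g$ contribute a polynomial in $n$, whose leading term is given by the degree of the Jacobian locus. For triply periodic minimal surfaces of genus three we evaluate the coefficient completely.

## 1. Introduction

Several counting problems on Riemann surfaces are solved by intersection numbers. Mirzakhani expressed the frequencies of simple closed geodesics through $\psi$-classes [Mir]. Branched covers of a flat two-torus are counted asymptotically by Masur–Veech volumes [EO], for which intersection formulas were found in [Sau, CMS].

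Minimal surfaces pose a problem of the same kind, studied in negative curvature in [CMN] and for minimal Lagrangians in [LMN]. The simplest targets are flat tori. Every flat three-torus contains infinitely many minimal surfaces of each genus $g\geq 3$ [Tra]. These are saddle points of the area, so their natural count carries a sign. In this paper we determine the leading coefficient of the signed count, in every genus and dimension.

### The signed count

Fix $g\ge2$, $n\ge3$ and a flat torus $T=\mathbb R^n/\Lambda$. Throughout, $N=ng$ and $d=3g-3$. A *minimal surface* is a nonconstant conformal harmonic map $u\colon X\to T$ from a compact Riemann surface of genus $g$, up to isomorphism and translation. In particular, it is oriented. It is *nondegenerate* if it is an immersion and all its Jacobi fields come from translations.

Write $du=\operatorname{Re}\eta$ with $\eta=(\eta_1,\dots,\eta_n)$ holomorphic. Let $\mathbb E$ be the Hodge bundle, with Chern classes $\lambda_i$, and put $\lambda=\lambda_1$. Then $(X,\eta)$ lies in the space of *Weierstrass data*
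$$W=\{(X,\eta)\in\mathbb E^{\oplus n}\smallsetminus 0:\ Q(\eta)=0\},\qquad Q(\eta)=\sum_k\eta_k^2\in H^0(X,K_X^2).$$

Call an irreducible component $\mathcal W$ of $W$ *transversal* if $Q$ is transversal to the zero section at its general point. Such a component has dimension $N$, and every nondegenerate surface lies on exactly one of them. Let $\mathbb P\overline{\mathcal W}$ be the closure of $\mathcal W/\mathbb C^*$ in the bundle of lines $\mathbb P(\mathbb E^{\oplus n})$ over the stack $\overline{\mathcal M}_g$, and let $\zeta=c_1(\mathcal O(1))$.

Denote by $\mathcal N_j(\mathcal W;A)$ the number of nondegenerate minimal surfaces in $T$ that lie on $\mathcal W$, have Morse index $j$, and have area at most $A$. Each is weighted by $1/|\operatorname{Aut}(X,\eta)|$.

**Theorem 1.1.** *For every transversal component $\mathcal W$ and every flat torus $T$,*
$$\lim_{A\to\infty}\frac{\operatorname{vol}(T)^{2g}}{A^{N}}\sum_j(-1)^j\mathcal N_j(\mathcal W;A)=\frac{(2\pi)^N}{N!}\,I(\mathcal W),\qquad I(\mathcal W)=(-1)^{d}\int_{\mathbb P\overline{\mathcal W}}\zeta^{N-1}.$$
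*In particular, the limit lies in $\pi^{N}\mathbb Q$. Without the signs the limit also exists, and it is at most $\frac{(2\pi)^N}{N!}\int_{\mathbb P\overline{\mathcal W}}(\zeta+2\lambda)^{N-1}$.*

### Tori of large dimension

For a general curve, $H^0(K_X^2)$ is a quotient of $\operatorname{Sym}^2H^0(K_X)$. Let $\widetilde{\mathcal M}_g\to\overline{\mathcal M}_g$ be the closure of the resulting rational section of the Grassmann bundle of $\operatorname{Sym}^2\mathbb E$. Let $\mathcal Q$ be the universal quotient, of rank $d$.

**Theorem 1.2.** *For $n\ge2g$, the components of $W$ that dominate $\mathcal M_g$ are transversal. The sum of their numbers $I(\mathcal W)$ is*
$$P_g(n)=\int_{\widetilde{\mathcal M}_g}c(\mathcal Q^\vee)\,(1+2\lambda_1+4\lambda_2+\dots+2^g\lambda_g)^n .$$
*This is a polynomial in $n$ of degree $d$. For $g\ge4$,*
$$P_g(n)=\frac{2^d}{d!}\Big(\int_{\overline{\mathcal M}_g}\lambda^d\Big)\Big(n^d-\frac{13d}{2}\,n^{d-1}+O(n^{d-2})\Big).$$

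In low genus the signs disappear.

**Corollary 1.3.** *For $g=2$ and $n\ge4$, the number of nondegenerate minimal surfaces in $T$ of area at most $A$ is asymptotic to*
$$\frac{(2\pi A)^N}{N!\operatorname{vol}(T)^{2g}}\,P_g(n).$$
*The same holds for the non-hyperelliptic ones when $g=3$ and $n\ge6$. Here*
$$P_2(n)=\frac{(n-1)(n-3)(2n-1)}{4320},\qquad P_3(n)=\frac{(n-1)(n-3)(n-5)(8n^3-24n^2+10n-3)}{8164800}.$$

### Triply periodic minimal surfaces

The classical case $g=n=3$ contains the surfaces of Schwarz and the gyroid.

**Theorem 1.4.** *In every flat three-torus $T$, the sum over nondegenerate minimal surfaces of genus three satisfies*
$$\sum_{\operatorname{Area}(u)\le A}(-1)^{\operatorname{ind}(u)}\ \sim\ -\frac{\pi^9}{893025}\,\frac{A^9}{\operatorname{vol}(T)^6}.$$

Thus surfaces of odd index outnumber those of even index by a positive proportion.

We do not evaluate the contribution of each index separately, and we do not count degenerate or branched surfaces. For $n=3$ and $g\ge4$ we leave the intersection number of Theorem 1.1 unevaluated. We do not know of a published conjecture predicting these formulas.

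### Related works

The Weierstrass representation in tori and the structure of genus three surfaces are described by Meeks [Mee]. Pirola [Pir] and Arezzo–Pirola [AP] used the period map of $W$ to prove existence theorems. Ejiri [Ej1, Ej2] studied the energy on Teichmüller space, showed that complex periods form a Lagrangian cone, and related the Morse index to the signature of the area form. Lemmas 2.1 and 2.2 are essentially his, and we include proofs to fix signs and constants.

The conversion of a period volume into a top power of the tautological class, and then into Segre classes, is the method of Sauvaget [Sau] and Chen–Möller–Sauvaget [CMS]. Signed counts of critical points by Chern forms appear in [AD, DSZ]. Lemma 2.3 is an elementary substitute for Kollár's theorem on Chern forms of Hodge metrics [Kol]. The genus one analogue of our problem is a count of sublattices, as in [Sch].

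### Organization of the paper

Section 2 identifies a signed period volume with $I(\mathcal W)$. Section 3 shows that this volume counts minimal surfaces, which proves Theorem 1.1. Section 4 proves Theorem 1.2 and Corollary 1.3, and Section 5 proves Theorem 1.4.

## 2. Signed volumes as intersection numbers

Over Teichmüller space we identify $H^1(X,\mathbb R^n)$ with a fixed vector space $V$ of dimension $2N$. The real period map $p(X,\eta)=[\operatorname{Re}\eta]$ is an isomorphism from each fiber of $\mathbb E^{\oplus n}$ onto $V$. Minimal surfaces in $T$ are the points of $W$ with $p(X,\eta)\in H^1(X,\Lambda)$. Their area is
$$a(X,\eta)=\frac{\mathrm i}4\sum_k\int_X\eta_k\wedge\bar\eta_k .$$
We normalize Lebesgue measure on $V$ so that $H^1(X,\mathbb Z^n)$ has covolume one. Then $H^1(X,\Lambda)$ has covolume $\operatorname{vol}(T)^{2g}$.

### 2.1. Energy and index

For $x\in V$, let $\mathcal E_x(X)=a(X,\eta)$, where $p(X,\eta)=x$. This is the energy of the harmonic map with periods $x$. Rauch's variational formula gives
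$$d\mathcal E_x(\mu)=c\operatorname{Re}\langle\mu,Q(\eta)\rangle \tag{2.1}$$
for a nonzero real constant $c$. So $W$ consists of the critical points of the functions $\mathcal E_x$.

**Lemma 2.1.** *A minimal surface is nondegenerate if and only if the Hessian of $\mathcal E_x$ is nondegenerate. In that case its Morse index is the index of the Hessian.*

*Proof.* Suppose $\eta$ vanishes at a point $P$. Extend $P$ to a local section of the universal curve and keep $x$ fixed. The value of $Q$ at $P$ is a sum of squares of functions vanishing at $X$, so its derivative is zero. By (2.1), the tangent vector given by evaluation at $P$ lies in the kernel of the Hessian.

Now let $u$ be an immersion. Consider the second variation of the Dirichlet energy in a variation $v$ of the map and a Beltrami differential $\mu$. For fixed $v$, its quadratic part in $\mu$ is positive definite, and its minimum is the second variation of area in the direction $v^\perp$. For fixed $\mu$, its quadratic part in $v$ is positive definite modulo constants, and its minimum is the Hessian of $\mathcal E_x$ at the class of $\mu$.

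Completing the square in both ways shows that the two indices agree. It also identifies the kernel of the Hessian with the space of Jacobi fields modulo translations. ∎

We use the Hessian to define nondegeneracy and index at all points of $W$. At a nondegenerate point, $Q$ is transversal to the zero section and $p|_W$ is a local diffeomorphism.

### 2.2. The period volume form

**Lemma 2.2.** *On the locus where $Q$ is transversal, the form $(\mathrm i\partial\bar\partial a)^N/N!$ vanishes at degenerate points. At nondegenerate points of index $j$ it equals $(-1)^{d+j}$ times the pullback of Lebesgue measure under $p$.*

*Proof.* Let $z_A=x_A+\mathrm iy_A$ and $z_B=x_B+\mathrm iy_B$ be the periods of $\eta$ on a symplectic basis. Sums below run over the $N$ pairs of coordinates. The bilinear relations give $a=\frac{\mathrm i}4\sum(z_A\bar z_B-z_B\bar z_A)$, hence
$$\mathrm i\partial\bar\partial a=-\frac12\sum(dx_A\wedge dx_B+dy_A\wedge dy_B).$$

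On a tangent vector with Kodaira–Spencer class $\mu$, the form $\sum(z_A\,dz_B-z_B\,dz_A)$ is a constant multiple of $\langle\mu,Q(\eta)\rangle$. It therefore vanishes on $W$, and so does $\sum dz_A\wedge dz_B$. Taking real parts, we obtain on $W$
$$\mathrm i\partial\bar\partial a=p^*\varpi,\qquad \varpi=-\sum dx_A\wedge dx_B .$$
The same identity holds on each fiber of $\mathbb E^{\oplus n}$, where the left side is positive. So $\varpi^N/N!$ is the Lebesgue form for the orientation that $V$ inherits from these fibers.

At a transversal point, the kernel of $dp|_W$ is the kernel of the Hessian. This proves the first claim.

At a nondegenerate point, the orientation sign of $dp|_W$ is that of the derivative of $Q$ along Teichmüller space with $x$ fixed. Here tangent and cotangent spaces carry their complex orientations. The identification $q\mapsto\operatorname{Re}\langle\cdot,q\rangle$ of the complex cotangent space with the real dual has orientation sign $(-1)^d$. By (2.1), the required sign is $(-1)^{d+j}$. ∎

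### 2.3. Extension to the boundary

We recall the standard description of periods near a stable curve [Fay, Mas]. On its Kuranishi space, the family has the equation $zw=t_e$ near each node $e$. Choose a symplectic basis such that each vanishing cycle is an integral combination $n_e\in\mathbb Z^g$ of the $A$-cycles. The normalized differentials $v_1,\dots,v_g$ extend to a frame of $\mathbb E$, and the period matrix is
$$\tau=\sum_e\frac{\log t_e}{2\pi\mathrm i}\,n_en_e^{\mathsf T}+\tau_0 \tag{2.2}$$
with $\tau_0$ holomorphic. Put $y_e=-\frac1{2\pi}\log|t_e|$ and $Y=\operatorname{Im}\tau$. After shrinking the chart, $y_e\ge1$ and
$$C^{-1}\Big(1+\sum_ey_en_en_e^{\mathsf T}\Big)\le Y\le C\Big(1+\sum_ey_en_en_e^{\mathsf T}\Big). \tag{2.3}$$

We write $dd^c=\frac{\mathrm i}{2\pi}\partial\bar\partial$.

**Lemma 2.3.** *Let $Z$ be a smooth projective variety of dimension $m$, let $D=\{s=0\}$ be a divisor, and let $\ell=-\log\|s\|^2\ge 2$ for a smooth metric on $\mathcal O(D)$. Let $\theta$ be a smooth form representing $c_1(L)$ for a line bundle $L$. Suppose $\sigma=\theta+dd^cf$ is semipositive on $Z\smallsetminus D$, where $f$ is smooth there and $f=O(\log\ell)$. Then $\int_{Z\smallsetminus D}\sigma^m=L^m$.*

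*Proof.* First assume that $\theta$ is Kähler and that $\sigma$ dominates a Kähler form. The form $dd^c\ell$ extends smoothly to $Z$. So for small $\varepsilon>0$, the functions $f_\pm=f\pm\varepsilon\ell$ satisfy
$$(1-C\varepsilon)\sigma\le\theta+dd^cf_\pm\le(1+C\varepsilon)\sigma,$$
and $\pm f_\pm\to+\infty$ along $D$.

We have $(\theta+dd^cf_\pm)^m-\theta^m=dd^cf_\pm\wedge S_\pm$ with $S_\pm$ closed and positive. Apply Stokes' theorem to the relatively compact set $\{\pm f_\pm<R\}$, for a regular value $R$. The integral of this difference is nonnegative for $f_+$ and nonpositive for $f_-$. Letting $R\to\infty$ gives
$$(1-C\varepsilon)^m\int\sigma^m\le L^m\le(1+C\varepsilon)^m\int\sigma^m,$$
which proves the claim in this case.

In general, add $t$ times a Kähler form in an ample class. The claim holds for large integers $t$. All mixed terms are nonnegative, hence finite, so both sides are polynomials in $t$. Setting $t=0$ finishes the proof. ∎

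Let $c_j(\mathcal W)$ be the volume, for the pullback of Lebesgue measure, of the set of nondegenerate points of index $j$ with $a\le1$ in the orbifold $\mathcal W$.

**Proposition 2.4.** *For a transversal component $\mathcal W$,*
$$\sum_j(-1)^jc_j(\mathcal W)=\frac{(2\pi)^N}{N!}I(\mathcal W),\qquad \sum_jc_j(\mathcal W)\le\frac{(2\pi)^N}{N!}\int_{\mathbb P\overline{\mathcal W}}(\zeta+2\lambda)^{N-1}.$$

*Proof.* The function $a$ is a Hermitian metric on $\mathcal O(-1)$. The Chern form of the dual metric is $\omega=dd^c\log a$. On $\mathcal W$ we have
$$(\mathrm i\partial\bar\partial a)^N=Na^N\,\mathrm i\,\partial\log a\wedge\bar\partial\log a\wedge(2\pi\omega)^{N-1}.$$
Its integral over the unit discs in the fibers of $\mathcal O(-1)$ is $(2\pi)^N\omega^{N-1}$. In view of Lemma 2.2, we must show that $\omega^{N-1}$ has integral $\int\zeta^{N-1}$ and total variation at most $\int(\zeta+2\lambda)^{N-1}$.

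The Hodge metric on $\mathbb E$ is Griffiths semipositive [Gri]. Hence so is the metric on $\bigwedge^{g-1}\mathbb E=\mathbb E^\vee\otimes\det\mathbb E$, and on the quotient $\mathcal O(1)\otimes\det\mathbb E$ of its $n$-fold sum. Thus $\omega=\sigma_1-\sigma_2$, where $\sigma_1$ and $\sigma_2$ are semipositive Chern forms of the classes $\zeta+\lambda$ and $\lambda$.

Pull back to a smooth projective generically finite cover of $\mathbb P\overline{\mathcal W}$, with a divisor $D$ containing the boundary. By (2.3), Lemma 2.3 applies to $k_1\sigma_1+k_2\sigma_2$ for all positive integers $k_1,k_2$. Comparing coefficients gives
$$\int\sigma_1^i\sigma_2^{N-1-i}=\int(\zeta+\lambda)^i\lambda^{N-1-i}.$$
Both assertions follow by expanding $(\sigma_1-\sigma_2)^{N-1}$. ∎

## 3. From volumes to minimal surfaces

The volumes $c_j(\mathcal W)$ are volumes of unbounded regions in period space. To count lattice points in these regions we need to control their cusps.

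### 3.1. Lattice points in a cusp

Fix a chart as in Section 2.3, and impose $0\le\arg t_e<2\pi$. This trivializes $H^1$ and bounds $\operatorname{Re}\tau$. The constants below depend only on the chart, $n$ and $\Lambda$.

**Lemma 3.1.** *Let $A\ge1$ and let $R$ be large. Consider the $x\in H^1(X,\Lambda)$ with $|x|>R\sqrt A$ that are the periods of some point of $W$ over the chart with $a\le A$. Their number is $O\big(A^N(\log R)^{g-1}/R\big)$.*

*Proof.* Write $\eta=\sum_i(\alpha_i+\mathrm i\gamma_i)v_i$ with $\alpha_i,\gamma_i\in\mathbb R^n$. Then $x=(\alpha,\beta)$, where
$$\beta=(\operatorname{Re}\tau)\alpha-Y\gamma,\qquad 2a=\alpha^{\mathsf T}Y\alpha+\gamma^{\mathsf T}Y\gamma .$$
Let $\alpha_e+\mathrm i\gamma_e\in\mathbb C^n$ be the period of $\eta$ on the vanishing cycle $e$, so that $\alpha_e\in\Lambda$. By (2.2) and (2.3),
$$|\alpha|+|\gamma|\le C\sqrt A,\qquad y_e|\alpha_e|^2\le CA,\qquad \beta=-\sum_ey_e\,n_e\otimes\gamma_e+O(\sqrt A). \tag{3.1}$$

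*Step 1: conformality in a neck.* On $zw=t_e$, write
$$\eta=\Big(r+\sum_{k\ge1}(f_kz^k+h_kw^k)\Big)\frac{dz}z,\qquad 2\pi\mathrm i\,r=\pm(\alpha_e+\mathrm i\gamma_e).$$
Cauchy's estimate gives $|f_k|,|h_k|\le C\sqrt A$. The constant Laurent coefficient of $Q(\eta)=0$ is
$$r\cdot r+2\sum_kf_k\cdot h_k\,t_e^k=0.$$
With $\delta=\sqrt A\,e^{-\pi y_e}$, it follows that
$$\big||\alpha_e|^2-|\gamma_e|^2\big|+|\alpha_e\cdot\gamma_e|\le C\delta^2 .$$

If $|\alpha_e|\le\delta$, then $\gamma_e=O(\delta)$. Otherwise $|\gamma_e|\le C|\alpha_e|$, and the component of $\gamma_e$ parallel to $\alpha_e$ is $O(\delta)$. Since $y_e\delta=O(\sqrt A)$, formula (3.1) becomes
$$\beta=\sum_{e:\ \alpha_e\ne0}n_e\otimes b_e+O(\sqrt A),\qquad b_e\perp\alpha_e,\qquad|b_e|\le Cw_e\sqrt A. \tag{3.2}$$
Here $w_e=C'\sqrt A/|\alpha_e|$, with $C'$ chosen so that $w_e\ge1$.

*Step 2: counting $\beta$ for fixed $\alpha$.* By (3.2), $\beta$ lies in a zonotope. It is the sum of a cube of side $O(\sqrt A)$ and, for each $e$ with $\alpha_e\ne0$, of $n-1$ segments of length $O(w_e\sqrt A)$ in $n_e\otimes\alpha_e^\perp$. After enlarging the cube, the number of lattice points is bounded by a constant times the volume. The volume is a sum of determinants, so it is at most
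$$CA^{N/2}\max\prod_ew_e^{k_e}.$$
The maximum runs over linearly independent collections of these segments, with $k_e$ of them belonging to $e$.

Let $J$ be a nonempty set of nodes with $\alpha_e\ne0$, and let $\rho(J)$ be the rank of $\{n_e\}_{e\in J}$. Their segments lie in $\operatorname{span}\{n_e\}_{e\in J}\otimes\mathbb R^n$ and are orthogonal to $\alpha$. This whole space is not orthogonal to $\alpha$, because $\alpha_e\ne0$. Therefore
$$\sum_{e\in J}k_e\le n\rho(J)-1 .$$

Order the nodes by decreasing $w_e$, and greedily select a maximal independent family $n_{e_1},\dots,n_{e_s}$. Summation by parts, applied to the initial segments of this order, gives
$$\prod_ew_e^{k_e}\le w_{e_1}^{-1}\prod_{i=1}^sw_{e_i}^n .$$

*Step 3: summing over $\alpha$.* There are finitely many possible tuples $(e_1,\dots,e_s)$. Fix one, and require $2^{m_i}\le w_{e_i}<2^{m_i+1}$. A ball of radius $\rho>0$ about the origin contains $O(\rho^n)$ *nonzero* points of $\Lambda$. Since the $n_{e_i}$ are independent, there are $O\big(A^{N/2}\prod_i2^{-nm_i}\big)$ choices of $\alpha$.

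Combined with Step 2, this leaves $O(A^N2^{-m_1})$ pairs $(\alpha,\beta)$. Finally, $|x|>R\sqrt A$ forces $w_{e_1}\ge R/C$ by (3.2). Summing over $0\le m_i\le m_1$ and $2^{m_1}\ge R/(2C)$ proves the lemma. ∎

### 3.2. The asymptotic count

*Proof of Theorem 1.1.* Cover $\overline{\mathcal M}_g$ by finitely many relatively compact Kuranishi charts. Partition $\mathcal M_g$ into subanalytic pieces, one in each chart. We may count in each piece separately, working in the chart and dividing by the order of its finite group.

For $x\in V$, let $m(x)$ be the number of points of the piece at which $\mathcal E_x$ has a nondegenerate critical point of index $j$ and value at most one, with $(X,\eta)\in\mathcal W$. By (2.2), the function $m$ is definable in the o-minimal structure $\mathbb R_{\rm an,exp}$ [DM]. Nondegenerate critical points are isolated, so uniform finiteness shows that $m$ is bounded. Its level sets have boundaries of measure zero.

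The contribution of the piece to $\mathcal N_j(\mathcal W;A)$ is
$$\sum_{x\in H^1(X,\Lambda)}m\big(x/\sqrt A\big).$$
The terms with $|x|\le R\sqrt A$ form a Riemann sum. After division by $A^N$, they converge to $\operatorname{vol}(T)^{-2g}\int_{|x|\le R}m$. By Lemma 3.1, the other terms contribute $O((\log R)^{g-1}/R)$, uniformly in $A$. Letting $R\to\infty$ and summing over the pieces, we obtain
$$\lim_{A\to\infty}\frac{\operatorname{vol}(T)^{2g}}{A^N}\,\mathcal N_j(\mathcal W;A)=c_j(\mathcal W).$$
Proposition 2.4 completes the proof. ∎

The same argument shows that a proper $\mathbb C^*$-invariant subvariety of $\mathcal W$ contributes $o(A^N)$.

## 4. Tori of large dimension

Put $\Phi=1+2\lambda_1+\dots+2^g\lambda_g$. We use Mumford's relation $c(\mathbb E)c(\mathbb E^\vee)=1$ [Mum]. Under the projection from $\mathbb P(\mathbb E^{\oplus n})$, the class $\zeta^{N-1+k}$ pushes forward to the degree $k$ part of $c(\mathbb E^\vee)^n$. Hence, for a bundle $\mathcal F$ of rank $b$ on a base $B$ of dimension $b$,
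$$\int_{\mathbb P(\mathbb E^{\oplus n})}\zeta^{N-1}c_b(\mathcal F\otimes\mathcal O(2))=(-1)^b\int_Bc(\mathcal F^\vee)\,\Phi^n . \tag{4.1}$$

### 4.1. The components dominating $\mathcal M_g$

*Proof of Theorem 1.2.* Consider the map $\eta\mapsto\eta\eta^{\mathsf T}$ from $g\times n$ matrices to symmetric matrices. It is a submersion at matrices of rank $g$. The rank $r$ part of its zero fiber consists of matrices with isotropic row space, and has dimension
$$f(r)=r(n+g-r)-\frac{r(r+1)}2 .$$
For $n\ge2g$, the function $f$ is strictly increasing on $0\le r\le g$, and $f(g)=N-g(g+1)/2$.

Let $L$ be a linear space of symmetric matrices of codimension $d$. Its preimage is a cone, which is cut down to the zero fiber by $\dim L$ further equations. So the preimage has dimension $N-d$, and its part of rank less than $g$ has smaller dimension.

Now $\sum\eta_k^2$ defines a section of $\mathcal Q\otimes\mathcal O(2)$ on $\mathbb P(\mathbb E^{\oplus n})$ over $\widetilde{\mathcal M}_g$. By the above, its zero scheme has the expected dimension and is generically transversal, and all its components dominate the base. By Noether's theorem it agrees with $W/\mathbb C^*$ away from the hyperelliptic locus, and over all of $\mathcal M_2$ when $g=2$. Formula (4.1) gives the stated expression for $P_g(n)$.

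By Mumford's relation, $\log\Phi=2\lambda+(\text{terms of degree}\ge3)$. The two leading terms of $P_g(n)$ are therefore
$$\frac{n^d}{d!}\int(2\lambda)^d-\frac{n^{d-1}}{(d-1)!}\int c_1(\mathcal Q)(2\lambda)^{d-1}.$$
The first is positive because $\lambda$ is nef and big.

Away from the boundary and the hyperelliptic locus, $\mathcal Q$ is the bundle of quadratic differentials, with first Chern class $13\lambda$. For $g\ge4$, both loci have images of dimension at most $d-2$ in the Satake compactification. Divisors lying over them therefore have zero intersection with $\lambda^{d-1}$. Hence $\int c_1(\mathcal Q)\lambda^{d-1}=13\int\lambda^d$. ∎

### 4.2. Genus two and three

In genus three, Mumford's relation reads $2\lambda_2=\lambda^2$, $\lambda^4=8\lambda\lambda_3$ and $\lambda_3^2=0$. It gives
$$\log\Phi=2\lambda+\Big(8\lambda_3-\frac43\lambda^3\Big)+\frac25\lambda^5 .$$
The graded pieces $F_k$ of $\Phi^m$ are then $F_2=2m^2\lambda^2$ and
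$$\begin{aligned}F_3&=\tfrac43(m^3-m)\lambda^3+8m\lambda_3,& F_4&=\tfrac23(m^4-m^2)\lambda^4,\\ F_5&=\tfrac2{15}(2m^5-5m^3+3m)\lambda^5,& F_6&=\tfrac4{45}(m^6-5m^4+4m^2)\lambda^6.\end{aligned} \tag{4.2}$$
Moreover,
$$c(\operatorname{Sym}^2\mathbb E^\vee)=\Phi^{-1}c(\textstyle\bigwedge^2\mathbb E^\vee),\qquad c(\bigwedge^2\mathbb E^\vee)=1-2\lambda+\tfrac32\lambda^2+\big(\lambda_3-\tfrac12\lambda^3\big). \tag{4.3}$$
In genus two, the formulas for $F_2$ and $F_3$ hold with $\lambda_3=0$, and the first identity in (4.3) holds with $c(\bigwedge^2\mathbb E^\vee)=1-\lambda$.

*Proof of Corollary 1.3.* For $g\le3$ we have $\mathcal Q=\operatorname{Sym}^2\mathbb E$. Put $m=n-1$. We use $\int_{\overline{\mathcal M}_2}\lambda^3=1/2880$ and $\int_{\overline{\mathcal M}_3}\lambda^6=1/90720$ [Mum, Fab]. Then
$$P_2=\int(F_3-\lambda F_2)=\frac{m(m-2)(2m+1)}{4320},$$
$$P_3=\int\Big(F_6-2\lambda F_5+\tfrac32\lambda^2F_4+\big(\lambda_3-\tfrac12\lambda^3\big)F_3\Big)=\frac{m(m-2)(m-4)(8m^3-14m-9)}{90\cdot90720}.$$

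The function $\mathcal E_x$ is pulled back from Siegel space. Along geodesics there it is a nonnegative combination of exponentials, hence convex. The Torelli map is a local isomorphism in genus two, and at non-hyperelliptic curves in genus three. So all the surfaces in question have index zero, and the corollary follows from Theorems 1.1 and 1.2. ∎

## 5. Triply periodic minimal surfaces of genus three

Let $g=n=3$. If $\eta$ has no zero, it maps $X$ to a conic with degree two. Thus $X$ is hyperelliptic and, as in [Mee],
$$X:\ w^2=f(z),\qquad \eta=\big(1-z^2,\ \mathrm i(1+z^2),\ 2z\big)\frac{dz}w$$
for a binary octic $f$ with distinct roots. These data form an irreducible open subset of $W$, and they have no automorphisms. Its closure $\mathcal W$ contains all nondegenerate surfaces. It is transversal, because Schwarz's CLP surface has nullity three ([MR], see also [ES]).

### 5.1. The canonical conic

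Let $\overline{\mathcal H}\subset\overline{\mathcal M}_3$ be the closed substack of hyperelliptic curves. Its boundary divisors $\xi_0,\delta_1,\xi_1$ correspond to the splittings $2+6$, $3+5$ and $4+4$ of the branch points. By [CH],
$$28\lambda=3\xi_0+8\xi_1+8\delta_1. \tag{5.1}$$

**Lemma 5.1.** *The equation of the canonical conic extends to a line subbundle $\mathcal I\subset\operatorname{Sym}^2\mathbb E$ on $\overline{\mathcal H}$, generated at each point by a tensor of rank at least two. The class $\nu=c_1(\mathcal I^\vee)$ equals $\lambda/2-\xi_0/8$.*

*Proof.* Consider a stable rational curve with eight branch points, and contract its tails carrying two points. Every remaining node has at least three points on each side. Since $8<9$, the resulting curve is a chain.

Let $t_i$, for $i\in\{3,4,5\}$, be the smoothing parameter of the node with $i$ points on the side of $z=0$. Put $t_i=1$ if there is no such node. Locally the family is
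$$w^2=\sum_ju_jm_jz^j,\qquad m_j=\prod_{i<j}t_i^{\,j-i},$$
where the $u_j$ are holomorphic and are units at the vertices of the Newton polygon. The local equations of $\delta_1$ are $\sqrt{t_3}$ and $\sqrt{t_5}$, and that of $\xi_1$ is $t_4$.

Consider $v_k=\sqrt{m_{2k+2}}\,z^k\,dz/w$ for $k=0,1,2$. The components of the chain correspond to the edges of the Newton polygon. Rescale $z$ and $w$ on one of them. There $v_k$ tends to $z^k\,dz/w$ if $2k+2$ lies in that edge, and to zero otherwise. These limits are independent sections of the dualizing sheaf, so the $v_k$ form a frame of $\mathbb E$.

In this frame the conic is
$$q=v_0v_2-\sqrt{t_3}\,t_4\sqrt{t_5}\;v_1^2 .$$
It has rank at least two, and its determinant vanishes on $\xi_1+\delta_1$ with multiplicity one. Hence $2\lambda+3\nu=\xi_1+\delta_1$, and (5.1) gives the formula for $\nu$. ∎

**Lemma 5.2.** *We have $\int_{\overline{\mathcal H}}\lambda^5=1/10080$. In units of this number,*
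$$\lambda^4\nu=\tfrac12,\qquad\lambda^3\nu^2=-\tfrac3{16},\qquad\lambda_3\lambda^2=\tfrac18,\qquad\lambda_3\lambda\nu=\tfrac1{16},\qquad\lambda_3\nu^2=\tfrac1{32}.$$

*Proof.* On $\overline{\mathcal M}_3$ we have $[\overline{\mathcal H}]=9\lambda-\delta_0-3\delta_1$ [Fab], and $\lambda^5$ vanishes on the boundary. This gives the first value. The classes $\lambda_3$ and $\lambda^4=8\lambda\lambda_3$ vanish on $\xi_0$, which gives all the others except $\lambda^3\nu^2$.

For that one, parametrize $\xi_0$ by genus two curves $C$ with a point $P$ glued to its conjugate. As a map of stacks this has degree two. The class $\lambda^3$ is $1/2880$ times the class of a fiber $C$. The point $P$ meets its conjugate six times, so each branch of the node has cotangent degree $2+6=8$. Therefore
$$\int\lambda^3\xi_0^2=\frac12\cdot\frac{-16}{2880}=-\frac1{360}.$$
In the stated units, $\lambda^3\nu^2=\frac14-\frac{10080}{64\cdot360}=-\frac3{16}$. ∎

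### 5.2. The intersection number

*Proof of Theorem 1.4.* Put $\mathcal F=\operatorname{Sym}^2\mathbb E/\mathcal I$. Let $Z\subset\mathbb P(\mathbb E^{\oplus3})$ be the zero scheme, over $\overline{\mathcal H}$, of the section $\sum\eta_k^2$ of $\mathcal F\otimes\mathcal O(2)$. The cone over a fiber of $Z$ is the set of $3\times3$ matrices with $\eta\eta^{\mathsf T}=cq$ for some $c\in\mathbb C$.

The locus $c\ne0$ has dimension four whether $q$ has rank two or three. The locus $c=0$ consists of the tensors $\omega\otimes e$ with $e\in\mathbb C^3$ isotropic, and also has dimension four. So $Z$ has the expected dimension eight, and all its components dominate $\overline{\mathcal H}$.

One component is $\mathbb P\overline{\mathcal W}$. It has multiplicity one, because $\eta$ is invertible at its general point. The other is the product of $\mathbb P(\mathbb E)$ with a conic. There $\zeta=\zeta'+h$ with $h^2=0$, and $\zeta'^6=0$ by Mumford's relation. So $\zeta^8$ vanishes on it. By (4.1) and (4.3),
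$$I(\mathcal W)=\int_{\mathbb P\overline{\mathcal W}}\zeta^8=-\int_{\overline{\mathcal H}}\Phi^2\,\frac{c(\bigwedge^2\mathbb E^\vee)}{1+\nu}.$$

The locus where $q$ has rank at most one has class $4c_3(\bigwedge^2\mathbb E\otimes\mathcal I^\vee)$ [HT]. It is empty by Lemma 5.1, so this class vanishes. The fraction above therefore stops in degree two, and equals $1+G_1+G_2$ with
$$G_1=-2\lambda-\nu,\qquad G_2=\tfrac32\lambda^2+2\lambda\nu+\nu^2 .$$

For $m=2$, formula (4.2) gives $F_3=8\lambda^3+16\lambda_3$, $F_4=8\lambda^4$ and $F_5=4\lambda^5$. In the units of Lemma 5.2,
$$F_5+F_4G_1+F_3G_2=4-20+24=8 .$$
Thus $I(\mathcal W)=-8/10080=-1/1260$. Theorem 1.1 now gives the constant
$$-\frac{(2\pi)^9}{9!\cdot1260}=-\frac{\pi^9}{893025}. \qquad ∎$$
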